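\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Disjointness of Pascal adic transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Pascal adic transformation $T$, taken with two different Bernoulli measures $\mu_p$ and $\mu_q$, gives two systems which are disjoint in the sense of Furstenberg. More generally, for positive $j$ and $k$ the systems $(T^j,\mu_p)$ and $(T^k,\mu_q)$ are disjoint unless $j=k$ and $p=q$. There are no exceptional parameters. This solves the isomorphism problem for the Pascal adic systems and all of their powers. It also shows that for $p\neq 1/2$ the system is disjoint from its own inverse.
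\end{abstract}

\maketitle

\section{Introduction}

Vershik proposed the Pascal adic as a first example of an adic transformation on a nonstationary Bratteli diagram, \cite{Vershik}. The same map had appeared in work of Hajian, Ito, and Kakutani, \cite{HIK}. Its nonatomic ergodic measures are the Bernoulli measures $\mu_p$, $0<p<1$, so one map gives a continuum of measure-preserving systems. Each is totally ergodic and has entropy zero, \cite{MP}, and Janvresse and de la Rue proved that each is loosely Bernoulli, \cite{JdlR}. M\'ela \cite{Mela} and Frick \cite{Frick} found the same picture, a one-parameter family of loosely Bernoulli systems, for the limited scope adic transformations determined by polynomials.

These results do not tell any two members of the family apart. Classification and joinings are among the problems which Petersen lists as unresolved even for the Pascal graph, \cite{Petersen}. In this paper we prove that the Pascal systems, together with their positive powers, are pairwise disjoint. We know of no earlier proof that any two of the systems $(T,\mu_p)$ are nonisomorphic. The closest earlier work concerns eigenvalues: see \cite{PS,Vershik2} for Vershik's weak mixing conjecture, and \cite{MP,FPS} for topological weak mixing. We do not assume weak mixing, which is contained in the disjointness of $T$ and $T^2$. We say nothing about self-joinings, or about the Euler adic of \cite{Frick}.

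We label the vertices of the Pascal graph by pairs $v=(a,b)$ of nonnegative integers. The \emph{level} of $v$ is $a+b$, and its \emph{height} is $h(v)=\binom{a+b}{a}$. A path $x\in X=\{0,1\}^{\N}$ passes at level $n$ through $v_n(x)=(a,b)$, where $a$ and $b$ count the ones and zeros among its first $n$ digits. Of the two edges into $(a,b)$, the one from $(a-1,b)$ is the smaller. Off a countable set the adic transformation is then
$$T(1^i0^m01z)=0^m1^i10z .$$
Under $\mu_p$ the digits are independent, and each is $1$ with probability $p$.

The cylinders terminating at $v$ form a tower of height $h(v)$. We let $t_n(x)\in[0,h(v_n(x)))$ be the position of $x$ in its tower at level $n$. One passage of an orbit through the tower at $v$ is a \emph{block of type $v$}. A block of type $(a,b)$ consists of a block of type $(a-1,b)$ followed by a block of type $(a,b-1)$.

Two systems are \emph{disjoint} if product measure is their only joining, \cite{Furstenberg}. Disjoint systems have no nontrivial common factor.

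\begin{theo}\label{main}
Let $p,q\in(0,1)$ and let $j,k$ be positive integers with $(j,p)\neq(k,q)$. Then $(X,T^j,\mu_p)$ and $(X,T^k,\mu_q)$ are disjoint.
\end{theo}

Interchanging the two digits carries $(T,\mu_p)$ to $(T^{-1},\mu_{1-p})$, \cite{MP}. This gives the full classification.

\begin{cor}
Let $j,k$ be nonzero integers. The systems $(X,T^j,\mu_p)$ and $(X,T^k,\mu_q)$ are isomorphic if $(k,q)$ equals $(j,p)$ or $(-j,1-p)$. In every other case they are disjoint.
\end{cor}

The proof compares two counts. Theorem \ref{matches} says that the name of a typical block at level $N$ can correlate with a given sequence at only $\exp(N^{1-c})$ offsets in an interval of its own length. Lemma \ref{spread} uses the primes dividing the heights to show that every joining in Theorem \ref{main} needs $\exp(cN/\log N)$ offsets. Sections \ref{blocks} through \ref{isolated} prove the spectral statement behind the first count: at most scales, the spectrum of a block has almost no mass in isolated peaks.

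Several devices are borrowed. Lemma \ref{loss} is a quantitative form of the Kink Lemma of \cite{MP}. The multiplier in Lemma \ref{rational} is of the kind used for summable homoclinic points in \cite{LSV}. Carries are counted in Lemma \ref{primes} as in \cite{GR,MRSTT}. Lemma \ref{EK} is an Erd\H{o}s--Kahane argument, a method applied to spectral measures in \cite{BS}. The induction on scales in Section \ref{counting} is in the spirit of \cite{DJ}, and the mean porosity argument in Section \ref{disjointness} goes back to \cite{KR}.

\section{Basic Blocks}\label{blocks}

Until Section \ref{disjointness} we fix $p$ and a real function $f$ of finitely many digits, with $|f|\leq 1$ and $\int f\,d\mu_p=0$. Positive constants $c,C$, and those implied by $\ll$, may depend on $p$ and $f$. Levels are assumed large. We write $e(t)=e^{2\pi it}$, $\|t\|$ for the distance from $t$ to $\Z$, and $\alpha(p)=-p\log p-(1-p)\log(1-p)$. For $\Theta\subset\R/\Z$, $B(\Theta,r)$ is the closed $r$-neighborhood of $\Theta$. Distance between vertices is measured in the maximum norm.

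A vertex $(a,b)$ at level $n$ is \emph{interior} if $a,b\geq \frac12\min(p,1-p)n$. It is \emph{central} if $|a-pn|\leq\sqrt n\log n$. Our proofs about central vertices are unchanged if this bound is multiplied by a constant, and we use this freely when passing to nearby vertices. A set of central vertices is \emph{rare} if, for some $c>0$, it has $O(N^{3/2-c})$ members at levels in $[N,2N]$.

Let $F_v(t)$, $0\leq t<h(v)$, be the value of $f$ at position $t$ of the tower at $v$. Put
$$S_v(\theta)=\sum_tF_v(t)e(t\theta),\qquad s_v=\frac{S_v}{h(v)},\qquad d\sigma_v=\frac{|S_v(\theta)|^2}{h(v)}\,d\theta .$$
The measure $\sigma_v$ has mass at most $1$. We use two standard inequalities, \cite{Montgomery}. If $\Theta$ is $\delta$-separated, the large sieve gives
\begin{equation}\label{sieve}
\sum_{\theta\in\Theta}|s_v(\theta)|^2\leq 1+\frac1{\delta h(v)} .
\end{equation}
If $m$ is a complex measure on $\R$ and $I$ runs over a partition of $\R$ into intervals of length $L$, then for every $\theta_0$,
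\begin{equation}\label{gallagher}
\int_{|\theta-\theta_0|\leq 1/L}|\widehat m(\theta)|^2d\theta\ll\frac1L\sum_I|m|(I)^2 .
\end{equation}

The \emph{chain} started at $v$ moves from $(a,b)$ to $(a-1,b)$ with probability $a/(a+b)$, and otherwise to $(a,b-1)$. It lists the types of the blocks containing a uniformly chosen position. It is also the law of $v_n(x),v_{n-1}(x),\dots$ given $v_n(x)=v$. By the triangle inequality $|s_w(\theta)|$ is a submartingale along the chain. Let $u_H$ be the first vertex of the chain with height at most $H$. Then
$$V_H(\theta)=\E|s_{u_H}(\theta)|^2$$
is nonincreasing in $H$. Suppose that $v$ is central at level $n$ and $\exp(n^{0.3})\leq H\leq h(v)$. By Hoeffding's inequality $u_H$ is interior with probability $1-O(n^{-2})$. In that case $h(u_H)\gg H$, and in every case $h(u_H)\geq H/n$. Hence $\E[H/h(u_H)]\ll1$.

Let $w_0=v,w_1,w_2,\dots$ be the chain observed at every third step. Put
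$$d_\theta(w)=\max\big(\|\theta h(w-(1,1))\|,\ \|\theta h(w-(2,1))\|\big).$$
We call $w$ \emph{noisy} for $\theta$ if $d_\theta(w)>\eps_0$, where the constant $\eps_0<1/16$ is chosen in Lemma \ref{EK}. Let $Y_i(\theta)$ be the number of noisy vertices among $w_0,\dots,w_{i-1}$.

\begin{lemma}\label{loss}
If $v$ is interior, then
\begin{equation}\label{onestep}
c\,d_\theta(v)^2|s_v(\theta)|^2\leq \E|s_{w_1}(\theta)|^2-|s_v(\theta)|^2 .
\end{equation}
There is $\rho<1$ with the following property. If $\tau$ is a stopping time such that $w_i$ is interior for $i<\tau$, then
\begin{equation}\label{holder1}
|s_v(\theta)|^2\leq\big(\E\rho^{Y_\tau(\theta)}\big)^{1/3}\,\E|s_{w_\tau}(\theta)|^2,
\end{equation}
and for every event $A$,
\begin{equation}\label{holder2}
|s_v(\theta)|^2\leq 2\,\E\big[\rho^{Y_\tau(\theta)}|s_{w_\tau}(\theta)|^2;A^c\big]+2\,\PP(A)^{1/3}\,\E\big[|s_{w_\tau}(\theta)|^2;A\big].
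\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be whichever of $v-(1,1)$ and $v-(2,1)$ attains $d_\theta(v)$. A block of type $v$ contains two adjacent blocks of type $u$, and they fill a proportion at least $c$ of it. Their joint contribution to $S_v(\theta)$ has modulus $2|\cos\pi\theta h(u)||S_u(\theta)|$. Thus $|s_v|\leq\E[\phi|s_{w_1}|]$, where $\phi$ equals $|\cos\pi\theta h(u)|$ on these two blocks and $1$ elsewhere. The Cauchy--Schwarz inequality gives \eqref{onestep}. H\"older's inequality gives $|s_v|^{3/2}\leq(1-c\,d_\theta(v)^2)\E|s_{w_1}|^{3/2}$. So $\rho^{Y_i}|s_{w_i}|^{3/2}$ is a submartingale for some $\rho<1$. Stop it at $\tau$ and use $\E[\psi|s|^{3/2}]\leq(\E\psi)^{1/4}(\E\psi|s|^2)^{3/4}$, which holds for $\psi\geq0$.
\end{proof}

This proof uses only the concatenation rule, so it applies to any family of words obeying that rule at the vertices concerned.

\begin{lemma}\label{compare}
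Let $v$ be central at level $n$ and let $K\geq1$.\\
1. If $\exp(n^{0.3})\leq H\leq h(v)$ and $\Theta$ is $1/(KH)$-separated, then
$$\sigma_v\big(B(\Theta,1/(KH))\big)\ll\sum_{\theta\in\Theta}V_H(\theta)+1/K.$$
2. If $\Theta$ is $1/h(v)$-separated, then
$$\sum_{\theta\in\Theta}|s_v(\theta)|^2\ll\sigma_v\big(B(\Theta,K/h(v))\big)+1/K.$$
\end{lemma}

\begin{proof}
Cut the tower into the blocks at which the chain first has height at most $H$. Let $u(P)$ be the type of the block starting at $P$. Form $S_u^{(l)}$ and $V_H^{(l)}$ from the words $(t/H)^lF_u(t)$. Then
$$S_v(\theta+\delta)=\sum_{l\geq0}\frac{(2\pi i\delta H)^l}{l!}\sum_Pe((\theta+\delta)P)\,S^{(l)}_{u(P)}(\theta).$$
By \eqref{gallagher} and the Cauchy--Schwarz inequality, the squared modulus of the inner sum has integral $O(h(v)V_H^{(l)}(\theta))$ over $|\delta|\leq1/H$. Therefore
$$\sigma_v\big(B(\theta,1/(KH))\big)\ll V_H(\theta)+K^{-2}\sum_{l\geq1}\frac{(2\pi)^l}{l!}V_H^{(l)}(\theta).$$
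By \eqref{sieve}, $\sum_\Theta V_H^{(l)}\ll K$, and the first statement follows.

The function $S_v$ is reproduced by a de la Vall\'ee Poussin kernel of order $h(v)$. Hence $|s_v(\theta)|^2\ll\int(1+h(v)\|\theta-\theta'\|)^{-2}d\sigma_v(\theta')$. Summing over $\Theta$ gives the second statement.
\end{proof}

\section{Rational Frequencies}\label{rationalsection}

Let $0<\eta<1/10$; its value is chosen in Section \ref{separated}. Let $\Q_n\subset\R/\Z$ be the set of rationals with denominator at most $\exp(n^\eta)$, and let $\M_n=B(\Q_n,e^{-\sqrt n})$.

\begin{prop}\label{wide}
Let $v$ be central at level $n$. If $\Theta$ is $\exp(n^\eta)/h(v)$-separated and disjoint from $\M_n$, then $\sum_{\theta\in\Theta}|s_v(\theta)|^2\leq1/n$.
\end{prop}

The proof uses two lemmas. Lemma \ref{rational} shows that a frequency with no noise in a small box is close to a rational which nearly clears the heights there. Lemma \ref{primes} will keep such rationals far apart. In this section $W=\lceil\log^4n\rceil$.

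A function on a set of vertices is a \emph{solution} if it obeys Pascal's rule $A(a,b)=A(a-1,b)+A(a,b-1)$. Put
$$\D A(a,b)=bA(a-1,b)-aA(a,b-1).$$
A direct computation shows that $\D$ takes solutions to solutions and that $\D h=0$. With $\zeta=e(1/6)$, the function $\zeta^{b-a}$ is a solution. Hence the functions
$$\phi_{l,i}=\D^l\big(2\operatorname{Re}\zeta^{\,b-a+i}\big),\qquad l\geq0,\ i=0,1,$$
are integer solutions.

\begin{lemma}\label{rational}
Let $\theta\in\R$. Let $z_1,z_2,\dots$ be a finite sequence of interior vertices at levels in $[n^{\eta/3},n]$, with consecutive terms at distance at most $3$. Suppose that $\|\theta h(z)\|<1/4$ whenever $z$ is within distance $W$ of some $z_i$. Then there are a rational $r$ and a positive integer $Q\leq e^W$ such that
$$Qrh(z)\in\Z\quad\text{and}\quad|\theta-r|h(z)\leq e^W$$
whenever $z$ is within distance $3$ of some $z_i$.
\end{lemma}

\begin{proof}
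Let $\mathsf x,\mathsf y$ be the shifts which lower $a$ and $b$ by one, and let $\chi=1-\mathsf{xy}$. Consider $\ell^1(\Z^2)$ modulo the closed ideal generated by $1-\mathsf x-\mathsf y$. Its characters are the pairs with $|\mathsf x|=|\mathsf y|=1$ and $\mathsf x+\mathsf y=1$, and $\chi$ vanishes at both of them. So $\chi$ has spectral radius zero. Some fixed power of $\chi$ is therefore congruent modulo $1-\mathsf x-\mathsf y$ to a Laurent polynomial of $\ell^1$ norm at most $1/2$. On solutions this power halves the supremum norm, at the cost of shrinking a box by a constant.

Work in the box of radius $W$ about one $z_i$, and let $A$ be the nearest integer to $\theta h$. Then $A$ is a solution, and $\D A=\D(A-\theta h)$ is an integer solution bounded by $n$. Hence $\chi^m\D A=0$ in the box of radius $W/2$, where $m=\lceil C\log n\rceil$.

On solutions $\chi=\mathsf x^2+\mathsf{xy}+\mathsf y^2$. So along a level, $\chi^m\D A=0$ is a recurrence of order $2m$. It is solved exactly by the combinations of $\zeta^{\pm2a}$ whose coefficients are polynomials in $a$ of degree less than $m$. Along a level, $\D^l\zeta^{b-a}$ is $\zeta^{-2a}$ times a polynomial of degree exactly $l$. Thus the $\phi_{l,i}$ with $l<m$ are a basis for the recurrence, and they are bounded by $2(2n)^m$. Apply Cramer's rule $\lfloor W/4\rfloor$ levels before $z_i$, and extend by Pascal's rule. In the box of radius $W/10$ we get
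$$Q\,\D A=\sum_{l<m}\sum_i c_{l,i}\phi_{l,i},$$
where $Q>0$ and the $c_{l,i}$ are integers of size at most $\exp(C\log^3n)$.

Put $A'=QA-\sum_{l\geq1}\sum_ic_{l,i}\phi_{l-1,i}$, so that $\D A'=c_{0,0}\phi_{0,0}+c_{0,1}\phi_{0,1}$. Let $5\leq\ell\leq W/100$ be prime. The left side is divisible by $\ell$ at every point with $a\equiv b\equiv0\pmod\ell$. The box contains such points with $b-a\equiv0$ and with $b-a\equiv1\pmod6$. So $\ell$ divides $2c_{0,0}+c_{0,1}$ and $c_{0,0}-c_{0,1}$, and hence both coefficients. The product of these primes is at least $e^{cW}$, so both coefficients vanish.

Now $\D A'=0$, which makes $A'/h$ constant along levels and hence constant. Call this constant $Qr$. Then $Q(A-rh)$ is an integer combination of the $\phi_{l,i}$, $l<m$, of size $\exp(O(\log^3n))$. This proves the lemma for one box.

Finally, $\chi^m$ annihilates these $\phi_{l,i}$, while $\chi^mh>0$. Thus $r=\chi^mA/\chi^mh$ is the same for consecutive boxes. The two expansions of $A-rh$ then agree at $2m$ consecutive points of a level, so they are equal. Hence one $Q$ serves for all the boxes.
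\end{proof}

We need the following case of the equidistribution estimate in \cite[Section 1]{MRSTT}. Let $\psi$ be a fixed smooth function on $\R/\Z$, let $i\in\{1,2\}$, and let $C$ be fixed. Then, uniformly for $0\leq y\leq P^C$,
\begin{equation}\label{equid}
\sum_{P<\ell\leq2P,\ \ell\text{ prime}}\psi(y/\ell^i)=\int_P^{2P}\psi(y/t^i)\frac{dt}{\log t}+o\Big(\frac P{\log P}\Big).
\end{equation}

\begin{lemma}\label{primes}
Let $z$ be interior at level $k\leq n$, and let $n^{\eta/4}\leq P\leq k^{0.9}$. Then $h(z)$ has a divisor $\Pi\geq e^{cP}$ with the following property. Suppose that $rh(z)\in\Z$, and that $rh(z')\in\Z$ for vertices $z'$ on at least $2P$ consecutive levels, all within distance $P^{1.5}$ of $z$. Then $rh(z)\in\Pi\Z$.
\end{lemma}

\begin{proof}
Write $z=(a,b)$. The exponent of a prime $\ell$ in $h(z)$ is the sum over $i\geq1$ of the carries
$$\lfloor k/\ell^i\rfloor-\lfloor a/\ell^i\rfloor-\lfloor b/\ell^i\rfloor=\{a/\ell^i\}+\{b/\ell^i\}-\{k/\ell^i\}\in\{0,1\}.$$
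Let $\Pi$ be the product of the primes $\ell\in(P,2P]$ for which the first carry is $1$ and no positive multiple of $\ell^2$ lies within $2P^{1.5}$ of $a$, $b$, or $k$. Since $a/P$ and $b/P$ tend to infinity, \eqref{equid} shows that $\{a/\ell\}$, $\{b/\ell\}$, and $\{k/\ell\}$ all have mean $1/2+o(1)$. So the first condition holds for a proportion $1/2+o(1)$ of the primes. The second fails only if $\|y/\ell^2\|\leq2P^{-1/2}$ for some $y\in\{a,b,k\}$ with $y\geq P^2/2$. By \eqref{equid} this affects a proportion $o(1)$. Hence $\Pi\geq e^{cP}$.

Given $\ell\mid\Pi$, choose $z'$ at a level congruent to $-1$ modulo $\ell$. Its first carry is $0$, and its other carries are those of $z$. So $\ell$ divides $h(z)$ once more than it divides $h(z')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{wide}]
Write $v=(a,b)$ and $L_k=\min(k,n-k)$. Call a vertex $(a',b')$ at a level $k\in[n^{\eta/2},n]$ \emph{admissible} if $|a'-ka/n|\leq\sqrt{L_k}\log n$. By Hoeffding's inequality, the chain is admissible at all these levels except with probability $\exp(-c\log^2n)$.

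For $k\equiv n\pmod3$, let $\tau_k$ be the first $i$ for which $w_i$ is at level $k$ or is not admissible. For $n^{\eta/2}\leq k\leq n-n^{\eta/2}$ put
$$\Theta_k=\{\theta\in\Theta:\E\rho^{Y_{\tau_k}(\theta)}>n^{-9}\},$$
and put $\Theta_k=\Theta$ for larger $k$. These sets shrink as $k$ decreases. We will prove the following.

\emph{Claim.} If $w$ is at level $k-3$ and within distance $3$ of an admissible vertex at level $k$, then $\Theta_k$ is $1/h(w)$-separated. For the least $k$, the set $\Theta_k$ is empty.

Given the claim, $\Theta_k$ is $1/h(w_{\tau_{k-3}})$-separated on every path. By \eqref{holder1} and \eqref{sieve}, the sum of $|s_v|^2$ over $\Theta_k\setminus\Theta_{k-3}$ is then at most $2n^{-3}$. Summing over $k$ proves the proposition. For $k>n-n^{\eta/2}$ the claim follows from the hypothesis, so we consider smaller $k$ and fix $\theta\in\Theta_k$.

\emph{A path with little noise.} Put $z_i=w_i-(\lfloor pW^2\rfloor,\lfloor(1-p)W^2\rfloor)$. Call the time $i$ \emph{dirty} if $\|\theta h(z)\|\geq1/4$ for some $z$ within distance $W$ of $z_i$. In that case $h(z)$ is a sum of at most four heights on a level congruent to $n-2$ modulo $3$. So there is a noisy vertex within $W+4$ of $z_i$ on a level congruent to $n$. If $w_i$ is admissible, the local limit theorem shows that the chain visits this vertex with conditional probability at least $c/W$, and does so before time $i+W^2$.

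Let $K=W^4$. A path with more than $K$ dirty times makes at least $W^2-1$ of these trials in disjoint time intervals. Except on an event of probability $e^{-cW}$, at least $cW$ of them succeed. Such paths contribute $o(n^{-9})$ to $\E\rho^{Y_{\tau_k}}$. So there is an admissible path from $v$ to level $k$ with at most $K$ dirty times, and we fix one.

The dirty times cut the others into at most $K+1$ \emph{stretches}. Lemma \ref{rational} assigns a rational to each stretch. Let $L=\lfloor n^{\eta/2}/3\rfloor$, and call a stretch \emph{long} if its length is at least $L^{0.8}$.

\emph{All long stretches have the same rational.} Restrict the stretches to a window of $L$ consecutive times. For $L^{0.7}\leq P\leq L^{0.8}$, call a rational \emph{$P$-supported} if it belongs to some restricted stretch of length at least $P$. List in order all restricted stretches whose rationals are $P$-supported. Let $m(P)$ be the number of adjacent pairs in this list with different rationals.

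Take such a pair, with rationals $r\neq r'$, at distance $g$ in time. Let $z$ be the last $z_i$ of the first stretch. The ratio of the heights of two vertices at distance $d$ is a quotient of integers at most $n^{O(d)}$. By Lemmas \ref{rational} and \ref{primes}, there is a positive integer $Q'\leq e^{4W}n^{Cg}$ with $Q'(r-r')h(z)\in\Pi\Z$. Also $|r-r'|h(z)\leq2e^Wn^{Cg}$. Hence $g\gg P/\log n$. So between the two stretches there is one of length at least $P'=P/(K\log^2n)$. It is not in the list, so its rational differs from both $r$ and $r'$. Therefore $m(P')\geq2m(P)$.

Since $(K\log^2n)^{2+\log_2K}=n^{o(1)}$, we can repeat this more than $\log_2K$ times, starting from $P=L^{0.8}$. But $m\leq K$, so $m(L^{0.8})=0$. Consecutive windows share $L^{0.8}$ times of some stretch. Thus all long stretches have one rational, $r=r(\theta)$.

\emph{Proof of the claim.} There are long stretches within $O(KL^{0.8})$ of both ends of the path. The one near $v$ gives
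\begin{equation}\label{close}
|\theta-r|\leq e^L/h(v).
\end{equation}
Let $P=\lfloor L_k^{0.85}\rfloor$. The long stretch near level $k$ has some $z_i$ within distance $O(\sqrt{L_k}\log n+KL^{0.8})$ of $w$. Also, $P$ of the last $L_k/3$ times lie in one stretch. Apply Lemma \ref{primes} at $w$. We get a positive integer $Q'=e^{o(P)}$ with $Q'rh(w)\in\Pi\Z$, where $\Pi\geq e^{cP}$ divides $h(w)$ and does not depend on $\theta$.

For distinct $\theta,\theta'\in\Theta_k$, the hypothesis and \eqref{close} give $0<\|r(\theta)-r(\theta')\|\leq2\|\theta-\theta'\|$. Hence $\|\theta-\theta'\|h(w)\geq e^{cP-o(P)}\geq1$. For the least $k$, the denominator of $r$ is at most $Q'h(w)\leq\exp(n^\eta)$. Then \eqref{close} puts $\theta$ in $\M_n$, which is excluded.
\end{proof}

\begin{cor}\label{major}
Let $\M_N^*=B(\Q_N,\exp(-N^{0.4}))$. Then $\sigma_{v_N(x)}(\M_N^*)\to0$ in $\mu_p$-measure.
\end{cor}

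\begin{proof}
The numbers $E_n(\theta)=\int|s_{v_n(x)}(\theta)|^2d\mu_p$ are nonincreasing in $n$. For rational $\theta$ they tend to $0$. If $\theta=0$, this follows from ergodicity and $\int f\,d\mu_p=0$. Otherwise let $\ell$ be a prime dividing the denominator. By Lucas' theorem no height at level $\ell^i-1$ is divisible by $\ell$. So $d_\theta$ is bounded below at every level $\ell^i+1$, and \eqref{onestep} forces the limit to be $0$.

Put $n_0=N$ and $n_{i+1}=\lfloor n_i^{1/4}\rfloor$. By Lemma \ref{compare} with $H=\exp(N^{0.3})$ and $K=N$, it suffices to show that the sum of $E_{n_1}$ over $\Q_N$ tends to $0$. When $n_i$ is large, $\Q_{n_{i-1}}$ is $\exp(-3n_i^{0.4})$-separated. So Proposition \ref{wide} applies to $\Q_{n_{i-1}}\setminus\Q_{n_i}$ at level $n_i$. Noncentral vertices are handled by \eqref{sieve}, because $\int h(v_n)^{-1}d\mu_p$ is exponentially small. Thus the sum of $E_{n_1}\leq E_{n_i}$ over this set is $O(1/n_i)$. The sets with $n_i\geq n_*$ contribute $O(1/n_*)$ in all. What remains lies in a finite set of rationals depending only on $n_*$. Let $N\to\infty$ and then $n_*\to\infty$.
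\end{proof}

\section{Separated Frequencies}\label{separated}

We now reduce the separation in Proposition \ref{wide} to a power of $n$. No Diophantine condition on $p$ is needed, because the ratio $a/n$ varies over the central vertices.

\begin{theo}\label{poly}
If $\eta$ is small enough, the following holds for all central $v$ outside a rare set. If $v$ is at level $n$, and $\Theta$ is $n^{0.6}/h(v)$-separated and disjoint from $\M_n$, then $\sum_{\theta\in\Theta}|s_v(\theta)|^2\leq n^{-c}$.
\end{theo}

Let $J=\lceil0.55\log n/(3\alpha(p))\rceil$. A segment $w_0,\dots,w_J$ is \emph{generic} if\\
1. $n^{0.54}\leq h(w_0)/h(w_J)\leq n^{0.56}$, and\\
2. whenever $1\leq\delta h(w_J)\leq n^{0.2}$, we have $d_\delta(w_i)>2\eps_0$ for at least $c_1J$ indices $i<J$.

\begin{lemma}\label{EK}
The constants $\eps_0,c_1,c>0$ can be chosen, depending only on $p$, so that for each level in $[n/2,n]$,
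$$\sum_v\PP_v(w_0,\dots,w_J\text{ is not generic})\ll n^{1/2-c},$$
where $v$ runs over the central vertices at that level.
\end{lemma}

\begin{proof}
Fix the sequence of $3J$ steps. If $i$ of them lower $a$, its probability is $(1+o(1))p^i(1-p)^{3J-i}$ for every central $v$. This probability also equals $h(w_J)/h(w_0)$. By Chernoff's bound, it suffices to treat sequences for which it lies between $n^{-0.555}$ and $n^{-0.545}$. For each such sequence we show that condition 2 fails for only $O(n^{0.48})$ vertices $v=(a,b)$.

Suppose it fails for $\delta$. Let $\xi=a/(a+b)$, and put
$$A_i=\big(\delta h(w_i-(1,1)),\ \delta h(w_i-(2,1))\big),\qquad i<J .$$
The entries lie between $c$ and $n^{0.76}$, and they decrease geometrically in $i$. Ratios of neighboring heights along the segment equal $\xi$ or $1-\xi$ up to $O(n^{-1}\log n)$. Hence $A_{i-1}=\Psi_i(A_i)+o(1)$, where
$$\Psi_i(y,y')=(y'/y)^{-l}(1-y'/y)^{l-3}\,(y,y')$$
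and $l$ is the number of steps lowering $a$ between $w_{i-1}$ and $w_i$. These maps do not depend on $v$ or $\delta$. They are Lipschitz on a cone about the ray $y'=py$.

Let $B_i\in\Z^2$ be nearest to $A_i$. Given $B_i$, there are $O(1)$ choices for $B_{i-1}$. Suppose that $A_i$ is large, which excludes $O(1)$ indices, and that $d_\delta\leq2\eps_0$ at both $w_i$ and $w_{i-1}$. If $\eps_0$ is small, there is then only one choice. So if $c_1$ is small, each value of $B_{J-1}$ leads to $O(n^{0.01})$ values of $B_0$.

The first entry of $B_{J-1}$ is an integer $0\leq m\ll n^{0.2}$. Since $\xi=p+O(n^{-0.49})$, there are $O(1)$ choices for the second entry. Finally, $B_0$ determines $\xi$ up to $O(n^{-0.54}/(1+m)+n^{-1})$. The number of possible $a$ is therefore
$$\ll\sum_{m\ll n^{0.2}}n^{0.01}\Big(1+\frac{n^{0.46}}{1+m}\Big)\ll n^{0.48}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
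Let $L=\lceil n^{2\eta}\rceil$. Let $\tau_0$ be the first $i$ such that either $i\leq J$ and $h(w_i)<n^{-0.56}h(v)$, or $i\geq J$ and $w_{i-J},\dots,w_i$ is not generic. The transition matrix from level $k$ to level $k-1$ has column sums $1+1/k$. So Lemma \ref{EK} gives $\sum_v\PP_v(\tau_0<L)\ll Ln^{1/2-c}$. If $\eta$ is small, then $\PP_v(\tau_0<L)\leq n^{-c/3}$ outside a rare set. Fix such a $v$.

For $\theta\in\Theta$, let $\tau(\theta)$ be the least of $\tau_0$, $L$, and the first $i\geq J$ with $Y_i(\theta)\geq c_1J/2$. We claim that on every path, $\{\theta:\tau(\theta)\geq i\}$ is $1/h(w_i)$-separated. For $i\leq J$ this follows from the hypothesis. Suppose it holds for some $i\geq J$. Let $\theta\neq\theta'$ both have $\tau>i$, and put $\delta=\|\theta-\theta'\|$. Then $d_\delta>2\eps_0$ at fewer than $c_1J$ of the vertices before $w_i$, and the segment ending at $w_i$ is generic. Since $\delta h(w_i)\geq1$, we must have $\delta h(w_i)>n^{0.2}$. Hence $\delta h(w_{i+1})\geq1$, which proves the claim.

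Apply \eqref{holder2} with $A_\theta=\{\tau(\theta)=L\}$. Off $A_\theta$, either $\tau(\theta)=\tau_0<L$ or $\rho^{Y_\tau}\leq\rho^{c_1J/2}$. By the claim and \eqref{sieve}, the first terms of \eqref{holder2} add up to
$$O\big(\PP(\tau_0<L)+L\rho^{c_1J/2}\big).$$
This is at most a negative power of $n$ if $\eta$ is small, and we now fix $\eta$. Likewise $\sum_\theta\E[|s_{w_L}(\theta)|^2;A_\theta]\leq2$. So the $\theta$ with $\PP(A_\theta)\leq n^{-1/4}$ contribute at most a negative power of $n$.

Since $h(w_L)<\exp(-n^\eta)h(v)$, the events $A_\theta$ are disjoint as $\theta$ runs over an arc of length $\exp(n^\eta)/h(v)$. Each such arc therefore contains at most $n^{1/4}$ of the remaining $\theta$. They split into $O(n^{1/4})$ sets to which Proposition \ref{wide} applies, and they contribute $O(n^{-3/4})$.
\end{proof}

\section{Offsets of Blocks}\label{offsets}

Let $v$ be central at level $n$, where $N\leq n<2N$ and $N$ is a power of $2$. For $\beta\in[1.2,1.4]$, stop the chain at the first vertex $v-(i,j)$ with $p^i(1-p)^j\leq N^{-\beta}$. This cuts the tower at $v$ into \emph{$\beta$-blocks}. They have $O(\log N)$ types, and their heights lie between $cH$ and $2H$, where $H=N^{-\beta}h(v)$. A \emph{lag} at $v$ is an integer
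$$\tau=M\,h(v-(2,1))-M'\,h(v-(1,1)),\qquad M_0\leq M\leq\log N,\quad|Mp-M'|\leq1,$$
where $M,M'$ are integers and $M_0$ is a large constant. We show that after a shift by a lag, the $\beta$-blocks have no preferred position relative to each other.

\begin{prop}\label{smooth}
There is $\kappa>0$ such that for each $\beta\in[1.2,1.4]$ the following holds for all central $v$ outside a rare set. Let $K=N^\kappa$, let $\tau$ be a lag at $v$, and let $I\subset[-KH,KH]$ be an interval of length $H/K$. Then there are $O(N^\beta/K)$ pairs $P,P'$ of starting points of $\beta$-blocks with $P+\tau-P'\in I$.
\end{prop}

\begin{proof}
The idea is that as $v$ varies, $\tau/h(v)$ moves faster than the blocks do. Put $\eps=N^{-\beta}$, $\Delta=\eps N^{0.58}$, $\xi=a/n$, and $\upsilon=1/n$.

The $\beta$-blocks are indexed by a set of step sequences $x$ which does not depend on $v$. Let $P_x(v)\in[0,1]$ be the starting point divided by $h(v)$. These points are $c\eps$-separated. The relative length of a block $l=i+j$ steps from $v$ is
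$$\frac{h(v-(i,j))}{h(v)}=\frac{\prod_{m<i}(\xi-m\upsilon)\prod_{m<j}(1-\xi-m\upsilon)}{\prod_{m<l}(1-m\upsilon)} .$$
As a function of $(\xi,\upsilon)$ it is $O(e^{-cl})$, and its logarithm has gradient $O(l^2)$. The point $P_x$ is a sum of such lengths, at most one for each $l$. So $|\nabla P_x|\leq C$. On the other hand, $s(v)=\tau/h(v)$ has
$$\partial_\xi s=Mp(1-p)+O(1),\qquad\partial_\upsilon s=O(M).$$

Fix $M$, $M'$, and a multiple $t_0$ of $\eps/K$ with $|t_0|\leq2K\eps$. Replace $s$ by $s-t_0$. Let $\phi\geq0$ be smooth with compact support and $\phi\geq1$ on $[-1,1]$. Put $\Phi(t)=\phi(Kt)-\phi(t)/K$ and
$$\Gamma(v)=\sum_{x,y}\Phi\Big(\frac{P_x(v)+s(v)-P_y(v)}{\eps}\Big).$$
It suffices to have $|\Gamma(v)|\leq1/(K\eps)$ for all $O(K^2\log N)$ choices of $M,M',t_0$.

\emph{Cells.} Let $\mathcal V$ be the set of vertices with $N\leq n<2N$ and $|\xi-p|\leq2N^{-1/2}\log N$. Divide it into cells by cutting the range of $n$ into intervals of length comparable to $\eps N^2$, and the range of $\xi$ into intervals of length comparable to $\Delta$. A cell has about $\Delta\eps N^3$ vertices, and on it $\upsilon$ varies by $O(\eps)$.

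Let $\gamma$ be the probability that two independent uniform vertices of a cell have $|\xi-\xi'|\leq C\eps$. If their levels are $n$ and $n+d$, this forces $\|ad/n\|\ll\eps N$, and then $a'$ is determined by $a$. For fixed $n$ and $0<|d|\ll\eps N^2$, the number of such $a$ is
$$\ll\big(|d|N^{-1/2}\log N+1\big)\,\eps N^2/|d| .$$
Sum over $n$ and $d$, and add the pairs with $d=0$. Since $\beta\leq1.4$, the total number of pairs is $O(|\mathcal V|\eps^2N^3)$. So the mean of $\gamma$ over the cells is $O(\eps/\Delta)$.

Call $v_0$ \emph{usable} if, from every vertex within distance $\log^2N$ of it, the first segment of the chain is generic with probability at least $1-N^{-c}$. By Lemma \ref{EK} the other vertices form a rare set, and we discard the cells which have no usable vertex. We will show that on each remaining cell,
\begin{equation}\label{cell}
\operatorname{mean}|\Gamma(v)|\ll\eps^{-1}K^CN^{-c}\big(1+\gamma\Delta/\eps\big),
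\end{equation}
with $c,C$ independent of $\kappa$. For small $\kappa$, the proposition then follows from Markov's inequality.

\emph{Freezing the blocks.} Fix a usable $v_0$ in the cell, and write $P_x=P_x(v_0)$. The displacements $e_x(v)=P_x(v)-P_x$ are $O(\Delta)$. The relative length of every $\beta$-block changes by a factor $1+O(\Delta\log^2N)$, so
$$|e_x-e_{x'}|\ll\Delta\log^2N\,|P_x-P_{x'}| .$$
Also $s(v)-s(v_0)\ll\Delta\log N=o(N^{-0.6})$. Cut $[0,1]$ into intervals $U$ of length about $N^{-0.6}$. If $P_x\in U$, only those $y$ with $P_y$ within $O(N^{-0.6})$ of $U+s(v_0)$ contribute to $\Gamma(v)$. Choose one such pair $x_U,y_U$, omitting $U$ if there is none, and put $D_U=s+e_{x_U}-e_{y_U}$. Then
$$\Gamma(v)=\sum_U\sum_{P_x\in U}G\big(P_x+D_U(v)\big)+O(\eps^{-1}KN^{-0.01}),\qquad G(t)=\sum_y\Phi\Big(\frac{t-P_y}\eps\Big).$$
Up to the same error, the mean of $|\Gamma|$ is $\sum_U\sum_{P_x\in U}g_U(P_x)$. Here $g_U(t)=\int G(t+t')\,dm_U(t')$, and $m_U$ is the image under $D_U$ of the uniform measure on the cell, weighted by the sign of $\Gamma$.

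The measure $m_U$ lives on an interval of length $O(\Delta\log N)$. If $M_0$ is large, $|D_U(v)-D_U(v')|\leq\eps$ implies $|\xi-\xi'|\leq C\eps$. So by \eqref{gallagher},
\begin{equation}\label{mhat}
\int|\widehat m_U(\delta)|^2d\delta\ll\gamma/\eps\quad\text{over every interval of length }1/\eps .
\end{equation}

\emph{Cancellation.} Group the $y$ into the larger blocks $z$ at which $p^i(1-p)^j$ first falls below $\Delta$. Each has $O(\Delta/\eps)$ members. We claim that
\begin{equation}\label{bragg}
\Big|\sum_{y\in z}e(\delta P_y)\Big|\ll N^{-c}\Delta/\eps\qquad\text{for }N^{-0.01}\leq\eps|\delta|\leq N^{0.1}.
\end{equation}
To see this, apply \eqref{holder1} at the vertex of $z$, with frequency $|\delta|/h(v_0)$, to the words which equal $\eps h(v_0)$ at the start of each $\beta$-block and $0$ elsewhere. Let $n'$ be the level of $z$. Stop at time $J$, or earlier if the height has dropped by a factor greater than $(n')^{0.56}$. This happens well before the $\beta$-blocks are reached, so the normalized sums there are $O(1)$. On a generic segment condition 2 applies and gives $Y_J\geq c_1J$. Since $v_0$ is usable, \eqref{bragg} follows.

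Let $g_{U,z}$ be the part of $g_U$ which comes from $y\in z$. Since the $P_x$ are $c\eps$-separated, Sobolev's inequality and Plancherel's theorem give
$$\sum_x|g_{U,z}(P_x)|^2\ll\eps\int(1+\eps^2\delta^2)\,|\widehat\Phi(\eps\delta)|^2\,\Big|\sum_{y\in z}e(\delta P_y)\Big|^2|\widehat m_U(\delta)|^2d\delta .$$
As $\Phi$ has integral zero, $|\widehat\Phi(t)|\ll\min(|t|,1,K^C|t|^{-3})$. This handles the $\delta$ outside the range of \eqref{bragg}. With \eqref{mhat} and \eqref{bragg}, the right side is $O(K^CN^{-c}\gamma\Delta^2/\eps^2)$.

There are $O(1/\Delta)$ pairs $U,z$ such that $g_{U,z}$ does not vanish on $U$. At each point, $O(\log N)$ of the $z$ contribute to $g_U$. Hence
$$\sum_U\sum_{P_x\in U}|g_U(P_x)|^2\ll\eps^{-1}K^CN^{-c}\,\gamma\Delta/\eps .$$
There are $O(1/\eps)$ points $P_x$, so the Cauchy--Schwarz inequality gives \eqref{cell}.
\end{proof}

\section{Isolated Frequencies}\label{isolated}

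Fix a finite set of values $\beta$ from $1.2$ to $1.4$ with gaps less than $\kappa$. A central vertex $v$ at level $n$ is \emph{regular} if every vertex within distance $\log^2n$ of it satisfies the conclusion of Theorem \ref{poly}, and that of Proposition \ref{smooth} for each of these $\beta$. The central vertices which are not regular form a rare set. At regular vertices, any unbounded separation is enough.

\begin{theo}\label{peaks}
For every $\eps>0$ there is $W$ such that the following holds for all regular $v$ at large levels $n$. If $\Theta$ is $W/h(v)$-separated and disjoint from $B(\Q_n,2e^{-\sqrt n})$, then $\sum_{\theta\in\Theta}|s_v(\theta)|^2\leq\eps$.
\end{theo}

We argue along a sequence of regular vertices $v$ with $n\to\infty$, and pass to subsequences when needed. All sets depend on $v$.

A set $E\subset\R/\Z$ is \emph{thin on $[\lambda_1,\lambda_2]$} if its intersection with each arc of length $n^{\lambda_2}/h(v)$ is covered by $n^{o(1)}$ arcs of length $n^{\lambda_1}/h(v)$. A set which is thin on two overlapping intervals is thin on their union. A set is \emph{nearly thin} if it becomes thin when a set of $\sigma_v$-measure $o(1)$ is removed. It is \emph{isolated at scale $H$} if it lies in $B(\Theta,1/(WH))$ for some $W/H$-separated $\Theta$, where $W\to\infty$. We may always assume that $W\leq\log n$.

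Lemmas \ref{bohr} and \ref{down} show that an isolated set is nearly thin on an interval of coarser scales. Lemma \ref{back} shows that a thin set is essentially isolated at some scale. Alternating the two lengthens the interval until Theorem \ref{poly} applies.

\begin{lemma}\label{bohr}
Suppose that $v$ satisfies Proposition \ref{smooth} for each of our values $\beta$. There is a set $\T(v)$, thin on $[1.2,1.4]$, with the following property. If $R$ is fixed and $\tau,2\tau,\dots,R\tau$ are lags at $v$, then
$$\sigma_v\big\{\theta\notin\T(v):\|\theta\tau\|\leq1/(10R)\big\}\ll1/R+o(1).$$
\end{lemma}

\begin{proof}
Fix $\beta$, take $H$ and $K$ from Proposition \ref{smooth}, and let $Z=\lceil\log^8N\rceil$. Cut the circle into arcs $I$ of length about $1/H$, and group them into bands $B$ of about $K$ consecutive arcs. Put
$$A(I)=\sum_u\sup_I|s_u|^2,\qquad A(B)=\sum_{I\subset B}A(I),$$
where $u$ runs over the types of $\beta$-blocks. By \eqref{sieve}, $\sum_BA(B)\ll\log N$. In each band, call the $Z^2$ arcs with largest $A(I)$ \emph{heavy}. The other arcs have $A(I)\leq A(B)/Z^2$.

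Let $\T_\beta$ be the union of the arcs at most two places from a heavy arc. It is thin on $[\beta,\beta+\kappa]$. Take the union of the arcs more than one place from every heavy arc, and let $\psi$ be the convolution of its indicator with the Fej\'er kernel of degree $\lfloor ZH\rfloor$. Then $0\leq\psi\leq1$, $\psi\geq1/2$ off $\T_\beta$, and $\psi\ll1/Z$ on heavy arcs. So for any two types,
$$\int_B\psi^2|S_uS_{u'}|^2\ll H^3A(B)^2/Z^2 .$$

For a lag $\tau'$, let $R_{u,u'}(\theta)=\sum e(\theta(P+\tau'-P'))$. The sum is over the starting points $P,P'$ of $\beta$-blocks of types $u,u'$ with $|P+\tau'-P'|\leq3ZH$. The degree of $\psi S_u\overline{S_{u'}}$ is less than $3ZH$, so
$$\int\psi(\theta)e(\theta\tau')\,d\sigma_v=\frac1{h(v)}\sum_{u,u'}\int\psi S_u\overline{S_{u'}}R_{u,u'}\,d\theta .$$
Proposition \ref{smooth} and \eqref{gallagher} give
$$\int_B|R_{u,u'}|^2\ll\frac KH\cdot ZK\cdot\Big(\frac{N^\beta}K\Big)^2=\frac{ZN^{2\beta}}H .$$
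Apply the Cauchy--Schwarz inequality on each band. Since $HN^\beta=h(v)$, we get $\int\psi e(\theta\tau')d\sigma_v\ll Z^{-1/2}\log^3N=o(1)$. Hence
$$\int\psi(\theta)\Big|\frac1R\sum_{i<R}e(i\theta\tau)\Big|^2d\sigma_v\leq\frac1R+o(1).$$
The integrand is bounded below when $\theta\notin\T_\beta$ and $\|\theta\tau\|\leq1/(10R)$. Take $\T(v)=\bigcap_\beta\T_\beta$.
\end{proof}

\begin{lemma}\label{down}
Let $E$ be isolated at scale $H=h(v)n^{-\lambda+o(1)}\leq h(v)$, where $0\leq\lambda\leq5$. Then $E$ is nearly thin on $[\lambda+1.2,\lambda+1.4]$.
\end{lemma}

\begin{proof}
Let $\Theta$ and $W$ be as in the definition. The sum $\sum_\Theta V_{H'}$ is monotone in $H'$, and by \eqref{sieve} it is bounded for $H'\geq H/W$. So for any fixed $C$ there is $H'\in[H/\sqrt W,H]$ with $\sum_\Theta(V_{H'/C}-V_{H'})=o(1)$. Write $w=u_{H'}$, and take $C$ so large that $u_{H'/C}$ comes at least three steps after $w$. Then \eqref{onestep} gives
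\begin{equation}\label{quiet}
\sum_{\theta\in\Theta}\E\big[d_\theta(w)^2|s_w(\theta)|^2\big]=o(1).
\end{equation}

The vertex $w$ is within $O(\log n)$ of $v$, so Lemma \ref{bohr} applies to it. Let $\T$ be the union of the sets $\T(w)$ over the possible $w$. Then $B(\T,2\log n/H')$ is thin on $[\lambda+1.2,\lambda+1.4]$. Let $\Theta'=\Theta\setminus B(\T,\log n/H')$. By the first part of Lemma \ref{compare}, with $K=W$, it suffices to show that $\sum_{\Theta'}V_{H'}\to0$.

Fix a large $R$, and choose integers $M\geq M_0$ and $M'$ with $|Mp-M'|\leq R^{-2}$. Let $\tau$ be the corresponding lag at $w$. Then $|\tau|\leq2R^{-2}h(w)$, and $\tau,\dots,R\tau$ are lags. Also $\|\theta\tau\|\leq(M+|M'|)d_\theta(w)$. So by \eqref{quiet}, the pairs $\theta,w$ with $\|\theta\tau\|>1/(20R)$ contribute $o(1)$.

For any other $\theta\in\Theta'$, the arc $B(\theta,\sqrt R/h(w))$ lies in the set whose $\sigma_w$-measure is bounded in Lemma \ref{bohr}. By the second part of Lemma \ref{compare}, the sum of $|s_w|^2$ over these $\theta$ is $O(R^{-1/2})+o(1)$. Since $R$ is arbitrary, the lemma follows.
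\end{proof}

\begin{lemma}\label{back}
Let $E$ be thin on $[\lambda_1,\lambda_2]$, where $\lambda_1<\lambda_2$. Up to $\sigma_v$-measure $o(1)$, the set $E$ is a union of two sets isolated at a common scale $H\in[h(v)n^{-\lambda_2},h(v)n^{-\lambda_1}]$.
\end{lemma}

\begin{proof}
We may assume that $\sigma_v(E)>0$, and we normalize $\sigma_v$ on $E$. There are at least $c\log n$ dyadic partitions of the circle with mesh between $n^{\lambda_1}/h(v)$ and $n^{\lambda_2}/h(v)$. The entropy of the finest, given the coarsest, is $o(\log n)$. So if $l\to\infty$ slowly enough, two of them, with meshes $2^{-i}$ and $2^{-i-2l}$, have conditional entropy $o(1)$. All but $o(1)$ of the mass then lies in the union of the heaviest small arcs, one from each large arc. Separate the even large arcs from the odd ones, and take $H=2^{i+l}$ and $W=2^l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{peaks}]
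If the theorem fails, there is a sequence of counterexamples with $W\to\infty$ and $W\leq\log n$. Let $E=B(\Theta,\sqrt W/h(v))$. By the second part of Lemma \ref{compare}, $\sigma_v(E)$ is bounded below.

The set $E$ is isolated at scale $h(v)W^{-3/4}$. By Lemma \ref{down} it is nearly thin on $[1.2,1.4]$. Suppose that it is nearly thin on $[\lambda_1,\lambda_2]\subset[0,5]$. Cut this interval into pieces of length $0.01$, and apply Lemmas \ref{back} and \ref{down} to each piece. This shows that $E$ is nearly thin on $[\lambda_1+1.21,\lambda_2+1.39]$. After three such steps we have a set $E'\subset E$ which is thin on $[4.83,5.57]$, with $\sigma_v(E\setminus E')=o(1)$.

Let $H=h(v)n^{-4.83}$ and $K=\log n$. Let $\Theta'$ be a maximal $1/(KH)$-separated subset of $E'$. It is a union of $n^{o(1)}$ sets which are $n^{0.7}/H$-separated. It misses $\M_{n'}$ for all levels $n'\leq n$ with $n-n'=O(\log n)$. Theorem \ref{poly} applies at every possible $u_H$, and gives $\sum_{\Theta'}V_H\leq n^{-c+o(1)}$. By Lemma \ref{compare}, $\sigma_v(E')\to0$, which is a contradiction.
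\end{proof}

\section{Counting Matches}\label{counting}

\begin{theo}\label{matches}
There are $c>0$ and sets $\mathcal G_N$ of central vertices at level $N$, with $\mu_p(v_N\in\mathcal G_N)\to1$, such that the following holds for each $\eps>0$ and all large $N$. Let $u\in\mathcal G_N$ and $G:\Z\to[-1,1]$. Then every interval of length $h(u)$ contains at most $\exp(N^{1-c})$ integers $t$ with
\begin{equation}\label{match}
\sum_mF_u(m)G(m+t)\geq\eps h(u).
\end{equation}
\end{theo}

We first show that a large set of integers contains a binary tree whose scales avoid a given small set. Fix an integer $k\geq2$ and a finite set $\mathcal B$ of integers. A \emph{tree of depth $0$} is a single integer. A \emph{tree of depth $d+1$} is a union of two trees $I_1,I_2$ of depth $d$, such that their diameters are at most $\tau/k$, where $\tau=\min I_2-\min I_1>0$, and $\lfloor\log_2\tau\rfloor\notin\mathcal B$.

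\begin{lemma}\label{tree}
Let $2^l\geq4k$. A set of integers which lies in a half-open interval of length $2^i$, $i\geq0$, and contains no tree of depth $d$, has at most $2^{(l+1)|\mathcal B|}(1+2^li)^d$ elements.
\end{lemma}

\begin{proof}
Let $m(i,d)$ be the largest possible size. Then $m(i,0)=0$, $m(0,d)\leq1$, and $m(i,d)\leq2m(i-1,d)$. Suppose that $[i-l,i]$ misses $\mathcal B$, which is true for all but $(l+1)|\mathcal B|$ values of $i$. Cut the interval into $2^l$ equal parts. The parts containing a tree of depth $d-1$ lie among $k+1$ consecutive parts, since otherwise there is a tree of depth $d$. Thus $m(i,d)\leq m(i-1,d)+2^lm(i-1,d-1)$. The bound follows by induction on $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{matches}]
Each vertex at level $n$ has probability $O(n^{-1/2})$. So the expected number of $n\leq N$ for which $v_n(x)$ is not regular is $O(N^{1-c})$. Each vertex of a path serves as $u_H$ for $O(\log N)$ powers of two $H\leq h(v_N)$. By Markov's inequality and Corollary \ref{major}, we can choose $\mathcal G_N$, with a smaller $c$, so that two things hold uniformly for $u\in\mathcal G_N$. First, $\sigma_u(\M_N^*)=o(1)$. Second, all but $N^{1-c}$ of the powers of two $H\in[1,h(u)]$ are \emph{good}, meaning that
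$$\exp(N^{0.9})\leq H\leq h(u)\quad\text{and}\quad\PP_u(u_H\text{ is not regular})\leq N^{-c}.$$

Let $k$ be a large power of $2^8$, depending on $\eps$. Let $\mathcal B$ be the set of $0\leq i\leq\log_2h(u)$ for which $2^ik^{1/8}$ is not good. Suppose that more than $\exp(N^{1-c/2})$ integers in the interval satisfy \eqref{match}. For large $N$, Lemma \ref{tree} finds among them a tree $I_0$ of depth $k$.

For each tree $I$ used in building $I_0$, let $m_I(\theta)$ be the mean of $e(t\theta)$ over $t\in I$. Average \eqref{match} over $I_0$, and apply the Cauchy--Schwarz inequality on an interval of length $2h(u)$. This gives $\int|m_{I_0}|^2d\sigma_u\geq\eps^2/2$. Let $\sigma$ be the restriction of $\sigma_u$ to the complement of $\M_N^*$, so that $\int|m_{I_0}|^2d\sigma\geq\eps^2/3$.

Along a random branch of the tree, $m_I(\theta)$ is a martingale bounded by $1$. So at every depth the mean of $\int|m_I|^2d\sigma$ is at least $\eps^2/3$. At some depth the mean of $\int|m_{I_1}-m_{I_2}|^2d\sigma$ is at most $4/k$. Hence some $I=I_1\cup I_2$ has
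$$\int|m_I|^2d\sigma\geq\frac{\eps^2}6,\qquad\int|m_{I_1}-m_{I_2}|^2d\sigma\leq\frac{24}{k\eps^2}.$$
For large $k$, the set
$$E=\{\theta\notin\M_N^*:|m_I(\theta)|\geq\eps/4,\ |m_{I_1}(\theta)-m_{I_2}(\theta)|\leq k^{-1/4}\}$$
therefore has $\sigma_u(E)\geq\eps^2/16$.

Let $t_i=\min I_i$ and $\tau=t_2-t_1$. Suppose that $\theta$ and $\theta+\delta$ lie in $E$, with $|\delta|\leq1/(2\tau)$. Then $m_{I_i}(\theta+\delta)=e(\delta t_i)m_{I_i}(\theta)+O(1/k)$. Comparing $i=1$ with $i=2$ gives $|e(\delta\tau)-1|\ll k^{-1/4}/\eps$, and so $|\delta|\ll k^{-1/4}/(\eps\tau)$.

Let $\Theta$ be a maximal $1/(2\tau)$-separated subset of $E$. Let $H=2^{\lfloor\log_2\tau\rfloor}k^{1/8}$, which is good. Then $\Theta$ is $ck^{1/8}/H$-separated and $E\subset B(\Theta,Ck^{-1/8}/(\eps H))$. By Lemma \ref{compare},
$$\eps^2\ll\E\sum_{\theta\in\Theta}|s_{u_H}(\theta)|^2+k^{-1/8}/\eps .$$
The vertices $u_H$ which are not regular contribute $o(1)$, by \eqref{sieve} and the bounds on $h(u_H)$ in Section \ref{blocks}. The regular ones have $h(u_H)\gg H$ and level $n\geq N^{0.9}$, so $B(\Q_n,2e^{-\sqrt n})\subset\M_N^*$. By Theorem \ref{peaks} their contribution is as small as we like once $k$ is large. This is a contradiction.
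\end{proof}

\section{Disjointness}\label{disjointness}

Let $(j,p)\neq(k,q)$, where by symmetry we may assume that $\alpha(p)\geq\alpha(q)$. Let $\nu$ be an ergodic joining of $(X,T^j,\mu_p)$ and $(X,T^k,\mu_q)$. At time $s$ the orbit of $(x,y)$ is at $(T^{js}x,T^{ks}y)$. We regard the blocks of both orbits as intervals of real time, so their lengths are divided by $j$ and by $k$. For vertices of $y$, the word central refers to $q$.

Given $N$, let $N'=\lfloor(\alpha(p)N+N^{0.6})/\alpha(q)\rfloor$. Put $u=v_N(x)$ and $u'=v_{N'}(y)$. When both are central, Stirling's formula gives
\begin{equation}\label{ratio}
h(u')/h(u)=\exp\big((1+o(1))N^{0.6}\big).
\end{equation}
The relative position of the two blocks is recorded by
$$Z(x,y)=\big(u,\ u',\ jt_{N'}(y)-kt_N(x),\ t_N(x)\bmod j\big).$$
Suppose that $Z$ takes the same value at two times. Let $d$ be the distance, in steps of $T$, between the starts of the two level $N$ blocks of $x$. Let $d'$ be the corresponding distance for the level $N'$ blocks of $y$. Then
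\begin{equation}\label{return}
kd=jd' .
\end{equation}

\begin{lemma}\label{spread}
There are sets $\Omega_N$ with $\nu(\Omega_N)\to1$ such that, for all large $N$ and every value $Z_0$,
$$\nu(\Omega_N\cap\{Z=Z_0\})\leq\exp(-cN/\log N).$$
\end{lemma}

When $\alpha(p)\neq\alpha(q)$, the two orbits have heights divisible by different primes, and the proof is short. When $\alpha(p)=\alpha(q)$ the primes are the same. In that case we show that each of many primes makes a hole in the set of times at which $Z=Z_0$, and we use the next lemma.

\begin{lemma}\label{porous}
Let $\mathcal S\subset\Z$ and $c_0>0$. Suppose that for each $s\in\mathcal S$ there are $M$ integers $i\in[0,i_0]$ such that $(s-2^i,s+2^i)$ contains an interval of length $c_02^i\geq4$ which misses $\mathcal S$. Then $\mathcal S$ has upper density at most $Ce^{-cM}$, where $c$ and $C$ depend only on $c_0$.
\end{lemma}

\begin{proof}
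Replace the points of $\mathcal S$ by unit intervals, and work in a very long interval. Call a dyadic interval \emph{porous} if one of its dyadic subintervals $m$ generations later misses $\mathcal S$, where $m$ is large in terms of $c_0$. Translate the dyadic grid at random. With probability $3/4$, the interval $(s-2^i,s+2^i)$ lies in one dyadic interval of length $2^{i+3}$, which is then porous. So for some translation, half of the points of $\mathcal S$ lie in at least $M/2$ porous intervals. For each of these points, at least $M/(2m)$ of the generations lie in one residue class modulo $m$. Within a fixed class, each porous interval removes a fraction $2^{-m}$ of its length. The density is therefore at most $2m(1-2^{-m})^{M/(2m)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{spread}]
In both cases below, we require on $\Omega_N$ that $v_n(x)$ and $v_n(y)$ be central for all $n\geq N$. This has probability tending to $1$.

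\emph{Case 1: $\alpha(p)>\alpha(q)$.} Choose $\lambda<1$ greater than $q$, $1-q$, and $\alpha(q)/\alpha(p)$. Let $\Pi$ be the product of the primes in $(\lambda N',N']$, so that $\Pi\geq e^{cN}$. Let $r=\lfloor\gamma N\rfloor$, where $\gamma>0$ is small. Consider the block of $x$ at level $N+r$, of type $v=(a,b)$, and the block of $y$ at level $N'+r$. We require on $\Omega_N$ that both contain all times $0\leq s\leq h(u)e^{c'N}$. For small $c'$ this has probability tending to $1$, because positions in a tower are uniformly distributed.

Suppose that $Z$ returns to its value at one of these times $s\geq h(u)$. Then $0<d<h(v)$. The number $d'$ is a sum of heights at level $N'$, at vertices whose coordinates are both less than $\lambda N'$. So $\Pi$ divides $d'$, and by \eqref{return} it divides $d$. On the other hand, $d$ is a sum of heights
$$h(v-(i,r-i))=h(v)\binom ai\binom b{r-i}\Big/\bigg(\binom{N+r}r\binom ri\bigg).$$
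So $h(v)$ divides $Qd$, where $Q=\binom{N+r}r\operatorname{lcm}(1,\dots,r)$. Since $N+r<\lambda N'$, the numbers $h(v)$ and $\Pi$ are coprime. Hence $Qd\geq\Pi h(v)$. But $Q<\Pi$ for small $\gamma$, which is a contradiction. The translates of $\Omega_N\cap\{Z=Z_0\}$ by the first $\lfloor e^{c'N}\rfloor$ multiples of $h(u)$ are therefore disjoint, and the bound follows.

\emph{Case 2: $q=p$ or $q=1-p$.} Let $\bar p=\max(p,1-p)$, and fix $\gamma>0$ with $\bar p+2\gamma<1$. Let $\ell$ be a prime in $[(\bar p+\gamma)N,(\bar p+2\gamma)N]$. By Lucas' theorem, a vertex $(a,b)$ at level $N$ has height congruent to $0$ modulo $\ell$ if $\max(a,b)<\ell$, and to $1$ if $\max(a,b)=\ell$. We call a block of the second kind a \emph{marker}.

Let $I$ be the largest block containing $x$ whose type has $\max(a,b)=\ell+1$. Let $I'$ be the corresponding block for $y$. Call $\ell$ \emph{proper} if both types have $\min(a,b)<\ell$. This has probability $1-o(1)$, uniformly in $\ell$. If $I$ has type $(\ell+1,b)$, it is the concatenation of blocks of types
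$$(\ell,b),\ (\ell,b-1),\ \dots,\ (\ell,N-\ell),$$
which we call its \emph{pieces}, followed by one exceptional block at level $N$. For proper $\ell$ each piece contains exactly one marker, at its right end. Since $N-\ell\gg N$, the length of a piece is comparable to the length of the part of $I$ after it. So the markers approach the right end of $I$ geometrically, and we say that $I$ \emph{points right}. If the type is $(a,\ell+1)$, the picture is reflected and $I$ \emph{points left}. The same holds for $I'$. If $j=k$, then $q=1-p\neq p$, so $I$ and $I'$ point in opposite directions.

The two pieces containing time $0$ are at levels at least $(1+\gamma/2)N$. They are longer than $h(u')e^{cN}$, and on their scale we may treat markers as points.

Fix a large constant $m_0$. Call a proper $\ell$ \emph{useful} if $x$ lies in piece number $m_0+2$ of $I$, counting from the largest. This means that the digit of $x$ at which $\max(a,b)$ reaches $\ell+1$ is followed by exactly $m_0+1$ digits of the other kind. Given the earlier digits, that event has probability at least $c$. Restrict to a set of $\gg N/\log N$ of our primes with gaps greater than $m_0+2$. By the law of large numbers, with probability tending to $1$ there are at least $cN/\log N$ useful primes. We require this on $\Omega_N$.

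\emph{Claim.} For useful $\ell$ there are a marker at a time $z$ and a radius $r$ with the following properties. The radius is comparable to the length of one of the two pieces containing time $0$, and $|z|\ll r$. The interval $(z-r,z+r)$ lies in $I\cap I'$ and misses the exceptional blocks. It contains no other marker of the same orbit and at most one marker of the other orbit. If $j=k$, it contains no other marker at all.

Suppose first that $I$ and $I'$ point the same way, so that $j\neq k$. By symmetry we may suppose that both point right and that $I$ ends no later than $I'$. Take the marker of the piece of $I$ which follows the piece containing $0$. Near this marker, the pieces of $I'$ have lengths comparable to their distance from the end of $I'$. That distance is at least their distance from the end of $I$. So we may take $r$ to be a small multiple of the length of the piece of $I$ containing $0$.

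Now suppose that they point in opposite directions. Reflecting time if necessary, let $I$ point to its right end $z_1$ and $I'$ to its left end $z_2$. Among any $m_0$ consecutive markers of $I$ there is one, at a distance $r_1$ from $z_1$, with no marker of $I'$ within $cr_1$. Indeed, those with $r_1>2(z_1-z_2)$ lie at least $r_1/2$ to the left of $I'$. Those with $r_1$ less than a small multiple of $z_1-z_2$ lie, with their neighborhoods, in an interval containing at most one marker of $I'$. That marker is close to at most one of them. There are only $O(1)$ other markers of $I$, so it is enough that $m_0$ be large. The same statement holds with $I$ and $I'$ exchanged.

If $z_2$ lies to the left of $I$, then $I'$ covers the first $m_0+1$ pieces of $I$, and we choose among the first $m_0$ markers of $I$. Otherwise $[z_2,0]\subset I\cap I'$, and we choose among the markers of the $m_0$ pieces of $I'$ just to the left of the piece containing $0$. This proves the claim.

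Replacing $r$ by $r/8$ if necessary, we may assume that any second marker in $(z-r,z+r)$ is within $r/8$ of $z$. Suppose that $Z=Z_0$ at some time in each of the two intervals $z\pm[r/4,r/2]$. Write both $d$ and $d'$ as sums of heights at level $N$. Modulo $\ell$, each counts the markers of its orbit between the two times. So $(d,d')$ is congruent to $(1,0)$ or $(0,1)$, or else to $(1,1)$ with $j\neq k$. Each possibility contradicts \eqref{return}. Hence $Z\neq Z_0$ throughout one of the two intervals.

The lengths of the pieces containing $x$ grow geometrically with $\ell$, and so do those for $y$. The useful primes thus give holes at $\gg N/\log N$ different dyadic scales. Apply Lemma \ref{porous} to the set of times at which an orbit visits $\Omega_N\cap\{Z=Z_0\}$. The ergodic theorem turns the bound on its density into the required bound on the measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
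Both systems are ergodic, because the Pascal adic is totally ergodic, \cite{MP}. So it suffices to show that every ergodic joining $\nu$ is product measure. If it is not, there are real functions $f,g$ of finitely many digits, bounded by $1$, with
$$\int f\,d\mu_p=0\quad\text{and}\quad\int f(x)g(y)\,d\nu=2j\eps>0 .$$

Let $\Omega_N'$ be the set of $(x,y)\in\Omega_N$ such that $u\in\mathcal G_N$, the level $N$ block of $x$ lies within the level $N'$ block of $y$, and
$$\sum_sf(T^{js}x)g(T^{ks}y)\geq\eps h(u),$$
where the sum is over the times in that block of $x$. By Theorem \ref{matches}, Equation \eqref{ratio}, and the ergodic theorem, $\nu(\Omega_N')\to1$.

We count the values $(u,u',t,i)$ of $Z$ on $\Omega_N'$. Fix $u$, $u'$, $i$, and the residue $t_0$ of $t$ modulo $jk$. There are $O(N^2)$ choices. Write $t=t_0+jkt'$. For $m\equiv i\pmod j$, let $G(m)$ be the value of $g$ at position $(t_0+km)/j$ of the tower at $u'$, when that position exists. Let $G(m)=0$ otherwise. The sum above is then $\sum_mF_u(m)G(m+jt')$. By \eqref{ratio}, the possible values of $jt'$ lie in $\exp(2N^{0.6})$ intervals of length $h(u)$. So Theorem \ref{matches} shows that $Z$ takes at most $\exp(N^{1-c})$ values on $\Omega_N'$, for some $c>0$. By Lemma \ref{spread},
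$$\nu(\Omega_N')\leq\exp\big(N^{1-c}-cN/\log N\big)\to0 .$$
This contradiction shows that $\nu=\mu_p\times\mu_q$.
\end{proof}

\end{document}
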